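\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Kummer covers, Seifert forms, and Zariski's question]
{Kummer covers of Newton diagrams, Seifert forms, and Zariski's multiplicity
question for surfaces}
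\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are isolated surface singularities in $\CC^3$ with the same
embedded topological type and different multiplicities. This answers Zariski's
multiplicity question in the only dimension where it was still open. The examples
are Newton non-degenerate Kummer covers of two germs whose diagrams are, apart
from one face, mirror images of each other. Under suitable congruence conditions
we show that two such covers are topologically equivalent as soon as their
equivariant signatures agree. A relation between five lattices then allows us to
change the multiplicity without changing the signatures.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the embedded topology of surface singularities in $\CC^3$ and
what it remembers of their equations.

Zariski~\cite{Zar} asked whether two ambiently homeomorphic hypersurface germs in
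$\CC^n$ have the same multiplicity. The answer is positive for $n=2$, and for the
members of a $\mu$-constant family by Fern\'andez de Bobadilla and
Pe{\l}ka~\cite{FP}. Counterexamples were recently given, first for large
$n$~\cite{OAI1} and then for $n=4$~\cite{OAI2}. For surfaces, the results known to
us are all positive. Multiplicity two is a topological invariant~\cite{Nav}, and
the answer is yes among weighted homogeneous isolated singularities~\cite{Sae88},
among generalized semi-Brieskorn-Pham singularities~\cite{Sam}, and among Newton
non-degenerate singularities with a rational homology sphere link~\cite{BN}. Our
main result, Theorem~\ref{thm:main}, says that \emph{the answer is negative in
$\CC^3$, even for Newton non-degenerate isolated singularities}.

The case of surfaces has a difficulty of its own. For $n\geq4$ the integral Seifert
form determines the topological type~\cite{Dur}. For $n=3$ one also needs a
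diffeomorphism of the links, hence the same resolution graph, and this
diffeomorphism has to be compatible with the isometry of Seifert
forms~\cite{Sae99}.

Our starting point is the work of Artal, Cogolludo, and
Mart\'in-Morales~\cite{ACM}, where monomial transformations and Kummer covers
produce weighted L\^e-Yomdin singularities whose links are under control, in
particular pairs with the same abstract topology and different embedded topology.
We use similar tools with the opposite aim. In section~\ref{sec:mirror} we take a
germ whose weighted tangent cone is singular at a vertex of a weighted projective
plane, and we reflect the part of the Newton diagram lying over that vertex. The
two germs are equisingular. Their Kummer covers still have the same link, but they
need not have the same multiplicity. In section~\ref{sec:local} we prove that the
Seifert forms of the covers are isometric over every $\ZZ_p$, compatibly with one
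diffeomorphism of the links. In section~\ref{sec:global} strong approximation
leaves the equivariant signatures as the only obstruction.

The examples are constructed in section~\ref{sec:example}. The signatures are
matched by means of the classical Brauer relation between the subgroups of
$(\ZZ/2)^2$, familiar from the decomposition of Jacobians~\cite{KR}. The
construction relies on density and genericity arguments. The exponents are very
large, and we do not exhibit a numerical example.

\section{Kummer covers of mirror Newton diagrams}\label{sec:mirror}

All Newton diagrams will be convenient and all polynomials will be non-degenerate.
A \emph{face} is a compact two-dimensional face. Its \emph{level} is the value on it
of its primitive positive normal. An edge is \emph{inner} if it lies on two faces,
and a triangle is \emph{inner} if its three edges are.

\subsection{Mirror pairs}

Fix an odd prime $\ka$. On the exponents of the monomials $X^iy^jZ^k$ consider
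\[
\iota(i,j,k)=(k,\,j+i-k,\,i),\qquad \alpha=j,\qquad
\alpha'=\alpha\circ\iota=j+i-k .
\]
The involution $\iota$ exchanges $X$ and $yZ$. Let $b\geq2$, $d\geq12$, and
$a=b+d-1$. Let $\tau$ be the sum of $y^b(X^d+(yZ)^d)$ and of monomials of higher
degree for the weights $(b,b-1,1)$, all of them with $j>k$. For a generic constant
$c$ put
\begin{align*}
\bar f&=X^a+cZ^{ab}+\tau(X,y,Z),& f&=\bar f(x^\ka,y,z^\ka),\\
\bar f'&=X^a+cZ^{ab}+\tau(yZ,y,X/y),& f'&=\bar f'(x^\ka,y,z^\ka).
\end{align*}
The quadrilateral face containing $X^a$ and $Z^{ab}$ is the \emph{body}. The other
faces form the \emph{tail}, and $\iota$ maps the tail of $\bar f$ onto that of
$\bar f'$. We assume that the tail contains a triangle with vertices $y^m$,
$Xy^{b'}$, $Zy^{b'+1}$, called the \emph{ear}.

\begin{defn}\label{def:adm}
The pair $(f,f')$ is an \emph{admissible mirror pair} if the diagram of $\bar f$
has the following properties. Congruences are modulo~$\ka$.
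\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} The endpoints $V,W$ of an inner edge are primitive vectors, they
satisfy $\alpha\equiv-\alpha'\not\equiv0$, and $\alpha(V)\not\equiv\alpha(W)$. On
the primitive direction of any other edge of the tail, $\alpha,\alpha'\not\equiv0$.
\item\label{A2} The levels are prime to $2\ka$ and their greatest common divisor
is~$1$.
\item\label{A3} The two primitive normals along an inner edge are independent
modulo $\ka$, and the first homology of the link of $\bar f$ has no $\ka$-torsion.
\item\label{A4} Every face which is not an inner triangle is also a face for
$\bar f'$. Besides the body and the ear, only two faces have an edge in a
coordinate plane. They are triangles exchanged by $\iota$, and these edges have
even lattice length.
\item\label{A5} Every face of $f$ and of $f'$ contains the $12$-fold dilate of a
unimodular triangle.
\end{enumerate}
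\end{defn}

Until the end of section~\ref{sec:global} the pair $(f,f')$ is admissible. The four
links are denoted by $K,K',\bar K,\bar K'$.

\begin{lem}\label{lem:down}
The Milnor open books of $\bar f$ and $\bar f'$ are isomorphic, by a map which
preserves the piece of the body and is given by $\iota$ on the pieces of the tail.
\end{lem}

\begin{proof}
Let $g\in GL_2(\CC)$ act on $(X,yZ)$ and consider $X^a+cZ^{ab}+\tau\circ g$. Blow up
with weights $(b,b-1,1)$. For $g$ in a Zariski open set containing the identity and
the transposition, the curve cut on the exceptional plane is smooth away from
$[0:1:0]$ and avoids $[1:0:0]$. In the chart at $[0:1:0]$ the map $g$ is a linear
change of coordinates. After undoing it, the terms coming from $X^a+cZ^{ab}$ lie
above the Newton diagram of $\tau$, because $a>d$. Hence one toric modification
resolves the whole family.
\end{proof}

\subsection{The links}

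We view the exponents of $f$ as the vectors $\ka V$, for $V$ an exponent of
$\bar f$, in the lattice $\Lambda=\{v\in\ZZ^3\mid\alpha(v)\equiv0\}$. After applying
$\iota$, the tail of $f'$ consists of the same vectors in
$\Lambda'=\{v\in\ZZ^3\mid\alpha'(v)\equiv0\}$. For a face $\Delta$ of $f$, let
$n_\Delta\in\Lambda^*$ be its primitive normal and $N_\Delta$ its level. For an edge
$e$, let $l_e$ be its lattice length and let $\Gamma_e\subset\Lambda^*$ consist of
the functionals which are constant on $e$. Their values on $e$ form a subgroup
$\ell_e\ZZ$.

\begin{lem}\label{lem:link}
Along the tail, $n_\Delta$, $\Gamma_e$, and $l_e$ are the same for $f$, $f'$,
and~$\bar f$. The levels of $f$ and $f'$ are $\ka$ times those of $\bar f$. The
links $K$ and $K'$ have the same plumbing graph, which is that of $\bar K$ except
for the genera. The plane spanned by an inner edge has the same intersection with
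$\Lambda$ and with~$\Lambda'$.
\end{lem}

\begin{proof}
We have $\Lambda^*=\ZZ^3+\ZZ\,\alpha/\ka$. By~\ref{A1}, an element of $\Lambda^*$
which is constant on an edge of the tail lies in $\ZZ^3$, and the primitive vector
of such an edge in $\Lambda$ is $\ka$ times the one in $\ZZ^3$. The same holds for
$\Lambda'$. Areas of faces are multiplied by $\ka$ in both cases. These data
determine the plumbing graph along the tail~\cite{Oka87}, and the Euler number of
the body is read from the divisor of $y$. Finally, the endpoints of an inner edge
are independent modulo $\ka$ by~\ref{A1} and~\ref{A2}, so $\alpha\equiv-\alpha'$ on
the plane they span.
\end{proof}

Thus $K$ is a union of circle bundles $K_\Delta$ over surfaces with boundary,
thickened tori, and solid tori. The covering $K\to\bar K$ is multiplication by $\ka$
on each boundary torus of each $K_\Delta$.

\subsection{The complement of the link}\label{sec:pieces}

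Let $M=S^5\setminus K$. Homology with coefficients in a $\ZZ[t^{\pm1}]$-algebra is
twisted by the linking number with $K$. Then $H=H_2(M;\ZZ[t^{\pm1}])$ is the Milnor
lattice, $t$ is the monodromy, and
\[
\ker(t-1)=H_2(K),\qquad H/(t-1)H=H_2(M)=H_1(K),
\]
where a curve in $K$ corresponds to its product with a meridian.

A toric resolution decomposes $M$ into pieces $M_\Delta$, glued along pieces $M_e$
for the inner edges, which meet along tori $M_V$. Up to homotopy, the piece of a
cell $\delta$ is $M_\delta^\circ=\{f_\delta\neq0\}\subset(\CC^*)^3$, with parts of
the coordinate planes added if $\delta$ meets them. We recall the standard
properties of these pieces.

The space $M_\Delta^\circ$ is a circle bundle, with fiber $n_\Delta$, over the
complement of a curve in $(\CC^*)^2$. Its infinite cyclic cover is the hypersurface
$\{f_\Delta=1\}$ of $(\CC^*)^3$, whose fundamental group is $\ZZ^3$~\cite{Oka80}.
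Hence $\pi_1(M_\Delta^\circ)=\ZZ^4$. The module
$W_\Delta=H_2(M_\Delta;\ZZ[t^{\pm1}])$ is killed by $t^{N_\Delta}-1$ and carries a
hermitian intersection form. The space $M_e^\circ$ is $T_e\times B_e$, where $T_e$
is a torus with $H_1(T_e)=\Gamma_e$ and $B_e$ is $\CC^*$ minus $l_e$ points. Let
$S_e$ be the first homology of the $\ell_e$-fold cyclic cover of $B_e$, and
$\omega_e$ its intersection form. A power $t^N$ of the monodromy is a product of
twists along the inner edges $e=\Delta\cap\Delta'$, with twist numbers
\begin{equation}\label{eq:twist}
N\,[\Gamma_e:\ZZ n_\Delta+\ZZ n_{\Delta'}]\,\ell_e/(N_\Delta N_{\Delta'}).
\end{equation}
By Lemma~\ref{lem:link}, \emph{$\iota$ identifies $M_e^\circ$, its local system, and
its twist number for $f$ and $f'$}. In general it does not identify the pieces
$M_\Delta$.

Let $\lambda\neq1$ be an eigenvalue; its order is odd. The tori $M_V$ are acyclic
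at $\lambda$, since the vertices are primitive. By the Mayer-Vietoris sequence the
Jordan blocks of the generalized eigenspace $H_\lambda$ have size at most two, and
its \emph{graded pieces} are
\[
S_\lambda:=\frac{H_\lambda}{\ker(t-\lambda)}=\bigoplus_eS_{e,\lambda},\qquad
U_\lambda:=\frac{\ker(t-\lambda)}{\im(t-\lambda)}
=\bigoplus_\Delta W_{\Delta,\lambda}\Big/\bigoplus_{e\subset\Delta}S_{e,\lambda},
\]
where $S_e$ is embedded in $W_\Delta$ by taking tubes. Both are non-degenerate
hermitian spaces over $\QQ(\lambda)$, and both sums are orthogonal. Let
$\sigma_\lambda(f)=\sum_\Delta\sigma_\lambda(\Delta)$ be the signature
of~$U_\lambda$.

If $\Delta$ is an inner triangle with vertices $\ka V_1,\ka V_2,\ka V_3$, then
$\{f_\Delta=1\}$ is an abelian cover of the complement of four lines. Its group
$A_\Delta$ is dual to $\Lambda/\sum\ZZ\ka V_i$, and it is generated by three
meridians $x_1,x_2,x_3$ with product $t$. After inverting $t-1$, the module
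$W_\Delta$ is free of rank one over the group ring of $A_\Delta$, and its
generator, the Pochhammer cycle, has self-intersection
\begin{equation}\label{eq:pham}
\pm(1-t^{-1})(1-x_1)(1-x_2)(1-x_3),
\end{equation}
see~\cite{Pham}. At a character with $x_i=1$ it is the tube over the Pochhammer
loop of the opposite edge. Up to a universal sign we obtain
\begin{equation}\label{eq:sig}
\sigma_\lambda(\Delta)=\sum\sign\bigl(\sin\pi a_1\,\sin\pi a_2\,\sin\pi a_3\,
\sin\pi(a_1+a_2+a_3)\bigr),
\end{equation}
where the sum runs over the points $\sum a_i\ka V_i\in\Lambda$ with $0\leq a_i<1$
and $e^{2\pi i\sum a_i}=\lambda$.

\begin{lem}\label{lem:indef}
Each non-zero $U_\lambda$ is indefinite at some complex embedding of
$\QQ(\lambda)$. So is $S_\zeta$, where $\zeta$ is a primitive $\ka$-th root of
unity.
\end{lem}

\begin{proof}
Choose the embedding $\lambda=e^{2\pi i\vartheta}$ with
$\frac13\leq\vartheta<\frac12$. By~\ref{A5} the curve $f_\Delta=0$ degenerates to a
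curve with an ordinary $12$-fold point. So, if $\lambda^{N_\Delta}=1$, the
Levine-Tristram form of the torus link $T(12,12)$ maps isometrically to
$W_{\Delta,\lambda}$, and this form is indefinite. For the inner edge of the body,
$B_e$ has $d\geq12$ punctures with monodromy $\zeta$, so both Hodge types occur in
$S_{e,\zeta}$.
\end{proof}

For the eigenvalue $1$ the blocks have size at most two, and the multiplicity is
$2g+2\gamma$, where $g$ is the total genus and $\gamma$ is the first Betti number of
the plumbing graph. Let $T_c\subset K_\Delta$ be the vertical torus through a
horizontal curve $c$. Then
\begin{equation}\label{eq:torus}
H_2(K)\to H\to H_1(K)\quad\text{sends}\quad
[T_c]\mapsto\pm N_\Delta[c]+\text{torsion}.
\end{equation}
Indeed, the pushed-off fiber of $K_\Delta$ differs from $n_\Delta$ by $N_\Delta$
meridians. The torus $c\times n_\Delta$ is homologous to a sum of tubes over fibers
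and of tori in the pieces $M_V$. The latter are torsion too: those of adjacent
vertices differ by tubes over curves in the plumbing tori, and those of the vertex
$y^m$ bound.

\section{Local isometries of the Seifert forms}\label{sec:local}

\subsection{Compatible isometries and their determinants}

Let $\cL$ be the Seifert form on $H$. It is unimodular, and we choose conventions
so that $\cL(v,w)=-\cL(tw,v)$. An isometry $H\to H'$ is \emph{compatible} with a
diffeomorphism $\beta:K\to K'$ if it induces $\beta_*$ on $H/(t-1)H=H_1(K)$. The
links carry the spin structures induced by the Milnor fibers. The following is the
topological version of a criterion of Saeki~\cite{Sae99}.

\begin{prop}\label{prop:top}
If an isometry of Seifert forms is compatible with a diffeomorphism of the links
preserving orientations and spin structures, then the two singularities are
ambiently homeomorphic.
\end{prop}

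\begin{proof}
The Milnor fibers are simply connected spin $4$-manifolds with connected boundary.
By Boyer~\cite[Theorem~0.7 and Proposition~4.1]{Boy}, a spin homeomorphism of the
boundaries and a compatible isometry of the intersection forms are induced by a
homeomorphism of the fibers. It identifies the variation maps, which are inverse to
the Seifert forms. By Orson and Powell~\cite[Theorem~A]{OP}, homeomorphisms of such
a manifold which fix the boundary and have the same variation are isotopic relative
to the boundary. So the open books are homeomorphic, and one takes cones.
\end{proof}

A \emph{place} is an ideal $\fm=\fm_0\cap\overline{\fm}_0$, where $\fm_0$ is a
maximal ideal of $\ZZ[t^{\pm1}]$ and $\bar t=t^{-1}$. Let $R$ be the completion at
$\fm$. The module $H\otimes\ZZ_p$ is the orthogonal sum of the modules
$H_\fm=H\otimes_{\ZZ[t^{\pm1}]}R$ over the places containing $p$. We will construct
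an isometry at each place, keeping track of its determinants on the spaces
$U_\lambda$. These are measured as follows.

For an inner triangle, a set of representatives of $A_\Delta/\langle t\rangle$ gives
a basis of every $W_{\Delta,\lambda}$. We identify $\det W_{\Delta,\lambda}$ with
$\det W'_{\iota\Delta,\lambda}$ using these bases. Any other face belongs to both
diagrams, and we identify $W_\Delta$ with $W'_\Delta$ along a path of non-degenerate
coefficients. For the two triangles in~\ref{A4} we choose the paths so that $\iota$
becomes an involution. Finally, we identify the modules $S_e$ by $\iota$. The result
is an isomorphism $\rho_\lambda:\det U_\lambda\to\det U'_\lambda$.

\begin{lem}\label{lem:det}
The map $\rho_\lambda$ is an isometry, and so is its factor corresponding to each
inner triangle.
\end{lem}

\begin{proof}
Only inner triangles need an argument. By~\eqref{eq:pham} the discriminant is, up
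to a factor depending only on the area and the edges, the product of
$\prod_i(1-\chi(x_i))$ over the characters with $\chi(t)=\lambda$ and all
$\chi(x_i)\neq1$. Let $e$ be the edge opposite to $V_i$ and let $(n_\Delta,\nu)$ be
a basis of $\Gamma_e$. Then $x_i^{\pm h}=t^{\nu(e)}$, where $h$ is the lattice
height of $\Delta$ over $e$. So $\chi(x_i)$ runs $l_e$ times through the $h$-th
roots of $\lambda^{\pm\nu(e)}$. The characters to be omitted are those of the covers
of the $B_e$, and none belongs to two edges. By Lemma~\ref{lem:link} all these data
are the same for $f$ and~$f'$.
\end{proof}

A \emph{facial unit} at $\fm$ is a function on the eigenvalues $\lambda\neq1$ of
$H_\fm$ of the form
\[
\lambda\longmapsto\prod_{\Delta:\ \lambda^{N_\Delta}=1}u_\Delta(\lambda),\qquad
u_\Delta\in R/(t^{N_\Delta}-1),\quad u_\Delta\bar u_\Delta=1 .
\]

\subsection{The places not containing $t-1$}

\begin{prop}\label{prop:etale}
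If $t-1\notin\fm$, there is an isometry $H_\fm\to H'_\fm$ which induces $\iota$ on
each $S_\lambda$ and whose determinant on the $U_\lambda$, relative to
$\rho_\lambda$, is any prescribed facial unit.
\end{prop}

\begin{proof}
The levels are odd, so we may assume that $t-\bar t$ is a unit. Then the Seifert
form is equivalent to the intersection form, and there is $\vartheta\in R$ with
$\vartheta+\bar\vartheta=1$. Moreover, unimodular hermitian forms on free modules
over $R/(t^N-1)$ are classified by their rank.

With coefficients in $R$, the $M_V$ are acyclic and $M_\Delta$ has homology only in
degree two. Discard the edges for which $T_e$ is acyclic. For the remaining ones,
the monodromy at each puncture of $B_e$ is non-trivial modulo $\fm$. So
$H_1(B_e;R)$ has a basis $s_1,\dots,s_{l_e}$, and $\omega_e$ is unimodular. For
$e\subset\Delta$ choose chains $b_i$ in $M_\Delta$ with $\partial b_i=s_i$, and a
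basis $(n_\Delta,\nu)$ of $\Gamma_e$. Put
\[
c_i=s_i\times\nu-(t^{\nu(e)}-1)\,b_i\in W_\Delta .
\]
Let $b_i',c_i'$ be the corresponding objects for the other face $\Delta'$ along $e$.
By Mayer-Vietoris, $H_\fm$ is obtained from $\bigoplus W_\Delta$ by adding the
generators $z_i=b_i'-b_i$ and the relations
\begin{equation}\label{eq:pres}
(t^{n(e)}-1)z_i=[n]\,c_i-[n]'c_i',\qquad n\in\Gamma_e .
\end{equation}
Here $[n]=(t^{q\nu(e)}-1)/(t^{\nu(e)}-1)$ if $n\equiv q\nu$ modulo $n_\Delta$, and
$[n]'$ is defined likewise for $\Delta'$.

Fix $\Delta$ and consider all its classes $c_i$ together. Let $D$ be the diagonal
matrix of the elements $t^{\nu(e)}-1\in\fm$. Pairing with the $c_i$ is $-D$ times
pairing with the $b_i$. The matrix $(b_i\cdot c_j)$ is $\pm\bigoplus\omega_e$ modulo
right multiples of $\bar D$, hence invertible. Therefore $W_\Delta=C_\Delta\perp
U_\Delta$, where $C_\Delta$ is free on the $c_i$ and $U_\Delta$ is the common kernel
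of the $b_i$. The module $U_\Delta$ is an orthogonal summand of $H_\fm$, so it is
unimodular. Adding elements of $C_\Delta$ to the $b_i$ replaces $(c_i)$ by
$(1-DX)(c_i)$ for an arbitrary matrix $X$, and does not change $U_\Delta$. By
successive approximation, using $\vartheta$, we can in this way add any hermitian
matrix $DY\bar D$ to the Gram matrix of the $c_i$. So we may assume that this Gram
matrix is block diagonal, with blocks depending only on $M_e^\circ$ and $n_\Delta$.

Make corresponding choices for $f'$, and send $z_i,c_i$ to their mirror images. For
an inner triangle, $U_\Delta$ and $U'_{\iota\Delta}$ are free of the same rank, and
we choose any isometry between them. For the other faces use $U_\Delta=U'_\Delta$.
By~\eqref{eq:pres} this defines a module isomorphism. It is an isometry on the
graded pieces, it induces $\iota$ on $S_\lambda$, and its determinant is a facial
unit by Lemma~\ref{lem:det}. The two forms now differ by a self-adjoint operator
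$1+n$, where $n$ lies in the nilpotent ideal of endomorphisms that vanish on the
graded pieces. Composing with $1-\vartheta n$ and iterating gives an isometry.

Finally, by~\ref{A5} each $W_\Delta$ contains the vanishing cycle of a node of the
curve $f_\Delta=0$, with self-intersection $\pm(1-t)(1-\bar t)$. It spans an
orthogonal summand $R/(t^{N_\Delta}-1)$ of $H_\fm$. Multiplying these summands by
scalars realizes all facial units.
\end{proof}

\begin{rem}\label{rem:sign}
The inner edge $e$ of the ear has $l_e=1$ and $\ell_e=\ka$. Changing the signs of its
generators in this proof, one may replace $\iota$ by $-\iota$ on the line
$S_{e,\zeta}$.
\end{rem}

\subsection{The places $(p,t-1)$ with $p\neq\ka$}

The winding number of $y$ is divisible by $\ka$ on every $\Gamma_e$. So for each face
of the tail it defines a class $y_\Delta$ in the first cohomology, with coefficients
in $\FF_\ka$, of the closed base curve of $K_\Delta$. This class is not zero, since
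the first homology of the affine curve maps onto that of $(\CC^*)^2$.

\begin{prop}\label{prop:p}
There is a diffeomorphism $\beta:K\to K'$, preserving the orientations, the spin
structures, the circle bundles, and the classes $y_\Delta$, with the following
property. For each $\fm=(p,t-1)$ with $p\neq\ka$, there is an isometry
$H_\fm\to H'_\fm$ compatible with $\beta$, inducing $\iota$ on each $S_\lambda$, and
whose determinant is the facial unit given by elements
$u_\Delta=\pm t^{k_\Delta}$ that do not depend on~$p$.
\end{prop}

\begin{proof}
\emph{Step 1: an isometry.} The group $\mu_\ka^2$ of the Kummer cover splits $H_\fm$
into an invariant and a non-invariant part. On the first one we use
Lemma~\ref{lem:down}. A non-trivial character of $\mu_\ka^2$ is non-trivial on $T_e$
for every edge of the tail. Hence the second part is an orthogonal sum of modules
$P_\Delta\subset W_\Delta$, and $P_\Delta/(t-1)$ is the non-invariant part of
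$H_1(K_\Delta;\ZZ_p)$, which we call the Prym part.

For a face of the tail, consider the complement of the curve in $(\CC^*)^2$, with
coefficients in such a character over $\overline{\FF}_p$. Its homology is
concentrated in degree two, since the torus is acyclic and the character is
non-trivial on the curve. So $P_\Delta$ is free over $R/(t^{N_\Delta}-1)$.
By~\eqref{eq:torus} its form reduces to the symplectic form of the Prym part. Every
symplectic isomorphism of Prym parts therefore lifts to an isometry
$P_\Delta\to P'_{\iota\Delta}$. This is Hensel's lemma for odd $p$, and it is
trivial for $p=2$, where $t=1$ on $P_\Delta$. For $p=2$ we choose the isomorphism to
preserve the quadratic forms given by the spin structures. This is possible because
they are invariant under automorphisms whose characteristic polynomials are the same
power of the $\ka$-th cyclotomic polynomial, which determines their Arf invariant.
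For the body we take the identity. Call the resulting isometry $g_p$.

\emph{Step 2: its determinant.} On the invariant part we compare two identifications
of the same pieces. They differ by homeomorphisms commuting with $t$. On a stratum
where $t$ acts freely, such a homeomorphism is a simple equivalence, so it
contributes $\pm\lambda^k$ with the sign and $k$ independent of $\lambda$. The other
strata are the points on the $X$-axis, which are fixed, and the boundary curves of
the two triangles in~\ref{A4}, which are exchanged and have even Euler
characteristic. They contribute~$1$. On $P_\Delta$ the determinant is a unit of norm
one. Its value at $t=1$ is a sign that compares two rational volumes with the
symplectic ones, so it does not depend on $p$. We remove the remaining factor by
$\diag(u,\bar u^{-1})$, with $u\equiv1$ modulo $t-1$, on a hyperbolic plane
of~$P_\Delta$.

\emph{Step 3: lifting twists.} For a vertical torus $T_c$ and $r\in\ZZ_p$, the map
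\[
v\longmapsto v+r\,\cL(v,[T_c])\,[T_c]
\]
is an isometry, trivial on $H_\lambda$ for $\lambda\neq1$. Let $q$ be the product of
the levels and of the order of the torsion of $H_1(K)$. By~\eqref{eq:torus}, the
action on $H_1(K;\ZZ_p)$ of any Dehn twist along a vertical torus, with exponent in
$q\ZZ_p$, is induced by such an isometry.

\emph{Step 4: the diffeomorphism.} The diffeomorphism $\bar K\to\bar K'$ of
Lemma~\ref{lem:down} lifts to the thickened and solid tori. By Lemma~\ref{lem:link}
the lift extends to a bundle-preserving diffeomorphism $\beta_0:K\to K'$. Mark a
point on each boundary torus of $K_\Delta$, and let $I_\Delta$ be the first homology
of $K_\Delta$ relative to these points. It carries the intersection form of the base
closed up by a planar surface. The spin structure is a quadratic refinement of this
form. Transfer splits $I_\Delta\otimes\ZZ_p$ orthogonally into the corresponding
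group for $\bar K$ and the Prym part. It respects the spin structures, because the
Jacobian $(xz)^{\ka-1}$ is a square.

So the map induced by $g_p$ on $H_1(K;\ZZ_p)$ comes from isomorphisms of the groups
$I_\Delta\otimes\ZZ_p$, and for $p=2$ these preserve the quadratic refinements. They
differ from $\beta_{0*}$ by elements of $G_\Delta(\ZZ_p)$, where $G_\Delta$ is the
group of automorphisms preserving the form, the boundary map, and the classes in the
boundary tori. This group is an extension of a symplectic group by a unipotent one,
and it is generated by the twists along vertical tori. Those with exponents in
$q\ZZ_p$ generate an open subgroup, which is everything if $p\nmid q$. By the
Chinese remainder theorem we can compose $\beta_0$ with a product of twists so that
the result $\beta$ is arbitrarily close to $g_p$ at the primes $p\neq\ka$ dividing
$2q$, and matches the classes $y_\Delta$ modulo~$\ka$. Then $\beta$ preserves the
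spin structures, and Step~3 makes each $g_p$ compatible with~$\beta$.
\end{proof}

The isometries between the generalized $1$-eigenspaces that induce $\beta_*$ form a
torsor under a unipotent group over $\QQ$. It is not empty by the proposition, so it
has a rational point.

\subsection{The place $(\ka,t-1)$}

This is where the Kummer covers cannot be split, and where~\ref{A3} is used.

\begin{prop}\label{prop:kappa}
For $\fm=(\ka,t-1)$ there is an isometry $H_\fm\to H'_\fm$ compatible with $\beta$
whose determinants on $U_\zeta$ and $S_\zeta$, relative to $\rho_\zeta$ and $\iota$,
are $\pm1$.
\end{prop}

\begin{proof}
Write $H$ for $H_\fm$. In $R=\ZZ_\ka[[t-1]]$ put
\[
T=t^{1/2}-t^{-1/2},\qquad\Theta=t^{\ka/2}-t^{-\ka/2},\qquad\Phi=\Theta/T,\qquad
\cO=R/\Phi .
\]
The only eigenvalues are the $\ka$-th roots of unity, and $\Theta^2H=0$. Every
stratum in A'Campo's formula~\cite{AC} has multiplicity divisible by $\ka$, except
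the point corresponding to $y^m$. So $1$ and $\zeta$ have the same multiplicity, and
the order of $H$ is $\Theta^{2g+2\gamma}$. The Seifert form is equivalent to the
non-singular hermitian pairing
\[
B(v,w)=\sum_{n\geq0}\cL(t^{n+1/2}v,w)\,t^{-n}\in\operatorname{Frac}(R)/R,
\]
where the series is summed as a rational function. On a minimal set of generators,
the inverse of a matrix of $B$ is a presentation matrix of $H$.

\emph{Step 1: the cycles of the graph.} By~\ref{A3}, $H/TH$ is free of rank
$2g+\gamma$. Let $\cG$ be the summand spanned by the curves in the $K_\Delta$.
By~\eqref{eq:torus}, the coefficient $Q$ of $T^{-2}$ in $B$ has radical $\cG$, and
the residue of $B$ on $\cG$ is $\ka^{-1}$ times a unimodular form. Comparing the
leading term of $\det B$ with $\Theta^{-2g-2\gamma}$ shows that the integral form
$\ka^2Q$ is unimodular on $(H/TH)/\cG$.

Lift a basis of a complement of $\cG$. The lifts span a free $R/\Theta^2$-module
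$H_0$ on which $\Theta^2B$ is unimodular. So $H=H_0\perp H_1$, with $H_1/TH_1=\cG$.
Do the same for $f'$ with the image of this basis under $\beta$. Since $\beta_*$ is
induced by a rational isometry, it preserves $Q$ and the residue on $\cG$.
Unimodular hermitian matrices over $R$ which agree at $T=0$ are congruent by a
matrix equal to $1$ at $T=0$. This gives the isometry on~$H_0$.

\emph{Step 2: the pairing at $\zeta$.} Let
$S=\bigoplus_eH_1(M_e;\cO)/\text{torsion}$, where $e$ runs over the inner edges. By
\ref{A1}, the monodromy at every puncture of $B_e$ has order $\ka$ in $\cO$. So $S$
is free of rank $\sum l_e$, and each $\omega_e/T$ is unimodular. Intersecting cycles
with the $M_e$ gives a map $H\to S$. By~\eqref{eq:twist} and~\ref{A3}, the form
$\Theta^2B$ modulo $\Phi$ is the pull-back of $\sum\epsilon_e\,\omega_e/T$, where the
$\epsilon_e$ are units which are the same for $f$ and~$f'$.

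Let $n$ be the number of faces of the tail. Define $\dv:S\to\FF_\ka^n$ by adding,
for each of them, the winding numbers of $y$ along the components on its edges, with
the boundary orientations. It is onto, since the dual graph is connected. We claim
that the image of $H$ is $\ker\dv$. One inclusion holds because $y$ does not vanish
on the pieces of the tail. For the other one, note that $H_1(M_\Delta^\circ;\cO)$ is
the kernel of the linking number on $\FF_\ka^4$. The classes in it with zero winding
number of $y$ come from any of the tori $T_e$, and they are spanned by the meridians
of $x=0$ and $z=0$. They can be moved through the tori $T_e$ to these planes, where
they bound. In the body, the meridian of $y=0$ bounds as well. So an element of
$\ker\dv$ can be capped off in all the faces.

The reduction of $\ker\dv$ modulo $TS$ has dimension $\sum l_e-n=\gamma$. The image
of $H_0$ is unimodular of rank $\gamma$. Let $S_1$ be its orthogonal complement. It
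follows that $H_1$ maps onto $TS_1$ and that $\dv$ identifies $S_1/TS_1$ with
$\FF_\ka^n$. The resulting form on $\FF_\ka^n$ depends only on $S$ and $\dv$. It is
the same for $f$ and $f'$, because $\iota$ identifies the modules $S$ and, as
$\alpha\equiv-\alpha'$ on inner edges, changes $\dv$ into $-\dv$.

\emph{Step 3: the classes $y_\Delta$.} Let $\nu:H_1\to S_1$ be $T^{-1}$ times the
above map. Suppose that $v\in H_1$ reduces to a curve $c$ in $K_\Delta$. Modulo $T^2$,
it is represented over $\cO$ by a lift of the tube over $c$ plus $T$ times a chain.
The lifted tube has boundary $\pm T$ times a push-off of $c$. Cut the chain along the
$M_e$ and evaluate the winding number of $y$. We find that $\dv\nu(v)$ is
$\pm y_\Delta(c)$ at $\Delta$ and zero at the other faces. So modulo $\fm$ the map
$\nu$ is $\pm(y_\Delta)_\Delta$, and it is preserved by~$\beta$.

\emph{Step 4: a normal form.} On lifts of a basis of $\cG$ we can now write
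\[
B=\frac{\Omega}{\Theta}+\frac{\nu^*G\nu}{\Phi^2},
\]
with matrices over $R$. Here $\Omega$ is invertible and skew-hermitian, $G$ is
invertible and hermitian of size $n$, and $\nu$ is onto. The matrices $\nu$ and $G$
may be changed modulo $\Phi$, which changes $\Omega$ by a multiple of $T$. By the
previous steps we may assume that $\Omega,\nu,G$ agree at $T=0$ for $f$ and $f'$,
and that the rows of $\nu(0)$ are supported on different faces. Then
$Y=\nu\Omega^{-1}\nu^*$ is divisible by $T$. We have
\[
B^{-1}=\Theta\,\Omega^{-1}
-T^2\,\Omega^{-1}\nu^*G\,\bigl(1+TYG/\Phi\bigr)^{-1}\nu\,\Omega^{-1}.
\]
This matrix is integral, with determinant $\Theta^{2g}$ up to a unit. So in the
discrete valuation ring $R_{(\Phi)}$ the matrix $1+TYG/\Phi$ has an integral inverse
and a unit determinant. Hence it is integral, and $\Theta$ divides $Y$.

Adding multiples of $\Theta$ to $\nu$, we reach $Y=0$ by successive approximation.
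Multiplying $\nu$ on the left by a matrix equal to $1$ at $T=0$, we make $G$
constant. The rows of $\nu$ are now isotropic for $\Omega^{-1}$. They can be
completed to a symplectic basis lifting a given one at $T=0$. Therefore
$(\Omega,\nu,G)$ is equivalent to its value at $T=0$ by a change of generators which
is trivial at $T=0$. This gives the isometry on~$H_1$.

The two determinants have norm one in $\QQ_\ka(\zeta)$, so they are of the form
$\pm u/\bar u$ with $u\equiv1$ modulo $T$. On $S_\zeta$ we remove the factor
$u/\bar u$ by a scalar on a cyclic orthogonal summand of $H_0$. On $U_\zeta$ we
remove it by $\diag(u,\bar u^{-1})$ on a hyperbolic plane of $H_1$ coming from the
genus of the body.
\end{proof}

\section{A criterion for topological equivalence}\label{sec:global}

\begin{thm}\label{thm:crit}
Let $(f,f')$ be an admissible mirror pair. If
$\sigma_\lambda(f)=\sigma_\lambda(f')$ for every root of unity $\lambda\neq1$, then
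the germs $\{f=0\}$ and $\{f'=0\}$ are ambiently homeomorphic.
\end{thm}

\begin{proof}
Take $\beta$ and the isometries of Propositions~\ref{prop:p} and~\ref{prop:kappa}.
Multiply $\rho_\lambda$ by the function defined by the elements $\pm t^{k_\Delta}$.
Then change the sign of $\rho_\zeta$, and the sign of $\iota$ on the edge of the ear,
if necessary, so that these isometries all have determinant one. At a place not
containing $t-1$, the map $\rho$ has been changed by a facial unit. Indeed, by
\ref{A2} some $N_\Delta/\ka$ is prime to the residue characteristic, so a sign at
$\zeta$ alone is facial. Proposition~\ref{prop:etale} and Remark~\ref{rem:sign} now
give isometries of determinant one at all the remaining places. We obtain isometries
$g_p:H\otimes\ZZ_p\to H'\otimes\ZZ_p$ compatible with~$\beta$.

By Landherr's theorem, hermitian spaces over $\QQ(\lambda)$ are classified by rank,
determinant, and signatures. So there are isometries $U_\lambda\to U'_\lambda$ with
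determinant $\rho_\lambda$. Isometries of the graded pieces lift to the generalized
eigenspaces~\cite{Mil}. Adding the rational isometry found for the eigenvalue $1$, we
get an isometry $g_0:H\otimes\QQ\to H'\otimes\QQ$ with
$g_0^{-1}g_p\in\mathbf G(\QQ_p)$ for all $p$. Here $\mathbf G$ is the group of
isometries which are trivial on $H_1(K;\QQ)$ and on the $S_\lambda$ with
$\lambda^\ka\neq1$, and have determinant one on $S_\zeta$ and on all the~$U_\lambda$.

The group $\mathbf G$ is an extension of $SU(S_\zeta)\times\prod SU(U_\lambda)$ by a
unipotent group. By Lemma~\ref{lem:indef} no simple factor over $\QQ$ is compact at
infinity. So $\mathbf G(\QQ)$ is dense in the group of finite adelic
points~\cite[Chapter~7]{PR}. The elements of $\mathbf G(\QQ_p)$ which preserve
$H\otimes\ZZ_p$ and act trivially on $H_1(K;\ZZ_p)$ form a compact open subgroup.
Choose $g\in\mathbf G(\QQ)$ such that $g^{-1}g_0^{-1}g_p$ lies in this subgroup for
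every $p$. Then $g_0g$ maps $H$ onto $H'$ and is compatible with $\beta$, and
Proposition~\ref{prop:top} applies.
\end{proof}

\section{Topologically equivalent surfaces with different multiplicities}
\label{sec:example}

We start from a symmetric diagram with nine pairs of distinguished edges, and we add
a vertex next to one edge of each pair. The nine changes of signature will cancel.
One of the new vertices will be the only monomial of lowest degree.

\subsection{A relation between signatures}

In $\QQ^3$, with basis $e_1,e_2,e_3$ and coordinates $v_1,v_2,v_3$, consider the
lattices $\Lambda_1=\langle e_1,e_2,2e_3\rangle$ and
$\Lambda_0=\langle e_1/2,e_2,e_3\rangle$. The three lattices between them are
\[
\Lambda_a=\ZZ^3,\qquad\Lambda_b=\Lambda_1+\ZZ(e_3+e_1/2),\qquad
\Lambda_c=\Lambda_1+\ZZ e_1/2 .
\]
Put $\alpha_j=v_1+jv_3$. Let $A,P,B\in\Lambda_1$ lie in the plane $v_3=0$, and let
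$C,D,E,E'\in\Lambda_1$ lie outside it. Let $C',D'\in\Lambda_a$ be obtained from $C,D$
by halving the third coordinate. Define
\[
s(C;\Lambda,j)=\sigma_\lambda(APC)+\sigma_\lambda(PBC)-\sigma_\lambda(ABC),
\]
where each term is computed by~\eqref{eq:sig} in the lattice
$\{v\in\Lambda\mid\alpha_j(v)\equiv0\bmod\ka\}$. Put
\[
s(C,D;\Lambda;j,j')=s(C;\Lambda,j)+s(D;\Lambda,j)-s(C;\Lambda,j')-s(D;\Lambda,j').
\]
Let $s_r$ be this expression for the data in row $r$ of Table~\ref{tab}. The last
three columns will be explained in \S\ref{sec:real}.

\begin{table}[ht]
\[
\begin{array}{c|c|c|c|c||c|c|c}
r&\pm&\text{apexes}&\Lambda&(j,j')&c_r&n_r&(\xi_2,\xi_3)\approx\\\hline
0&+&C',D'&\Lambda_a&(0,2)&1&(\ka,1,\ka)&(1,0)\\
1&-&C,E&\Lambda_a&(0,2)&1&(0,1,*)&(0,0)\\
2&+&C',E&\Lambda_a&(0,2)&1&(0,1,*)&(0,0)\\
3&-&E',D&\Lambda_a&(0,2)&1&(0,1,*)&(0,0)\\
4&+&E',D'&\Lambda_a&(0,2)&1&(0,1,*)&(0,0)\\
5&+&C,D&\Lambda_0&(0,1)&2&(\ka,1,*)/2&(0.5,0)\\
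6&-&C,D&\Lambda_b&(0,1)&-1/h&(\ka,\ka-2h,*)/2&(0.36,0.14)\\
7&+&C,D&\Lambda_c&(1,0)&1/h&(2\ka-2h,\ka-2h,*)/2&(0.5,0.14)\\
8&+&C,D&\Lambda_a&(1,2)&1/h&(h,3h-\ka,*)&(0.28,0.08)
\end{array}
\]
\caption{The nine modifications.}\label{tab}
\end{table}

\begin{lem}\label{lem:rel}
With the signs in Table~\ref{tab}, $\sum_r\pm s_r=0$ for every $\lambda$.
\end{lem}

\begin{proof}
Formula~\eqref{eq:sig} is a sum over lattice points, and the indicator functions
satisfy $1_{\Lambda_a}+1_{\Lambda_b}+1_{\Lambda_c}=1_{\Lambda_0}+2\cdot1_{\Lambda_1}$.
The map $\diag(1,1,2):\Lambda_a\to\Lambda_1$ fixes $A,P,B$, sends $C',D'$ to $C,D$,
and pulls $\alpha_j$ back to $\alpha_{2j}$. Hence
\[
s(C,D;\Lambda_a;0,1)+s_6-s_7=s_5+2s_0 .
\]
On the other hand, directly from the definitions,
\[
s(C,D;\Lambda_a;0,1)+s_8=s(C,D;\Lambda_a;0,2)=s_0+s_1-s_2+s_3-s_4 .\qedhere
\]
\end{proof}

\subsection{The shape of the diagram}\label{sec:real}

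The roots of $2h^2+1\equiv0$ modulo primes are equidistributed~\cite{DFI}. So we can
choose a large prime $\ka$ and a root $h$ with $h/\ka$ as close to $0.36$ as we wish.

Let $\mu(i,j,k)=i+k$; this functional is invariant under $\iota$. We will place row
$r$ in the diagram of $\bar f$ by an isomorphism $g_r:\Lambda\to\ZZ^3$ such that
\begin{equation}\label{eq:g}
n_r\circ g_r=v_1,\qquad
(\alpha,\alpha',\mu)\circ g_r\equiv(c_r\alpha_j,\,-c_r\alpha_{j'},\,v_2)\pmod\ka .
\end{equation}
The congruence is consistent with $g_r$ being an isomorphism, because
$c_r^2(j'-j)$ times the covolume of $\Lambda$ is $\pm2$ modulo $\ka$ in every row. It
is consistent with the first equation, provided that the integer $*$ lies in the
appropriate class modulo $\ka$. Indeed, it requires $n_r\equiv\alpha$ for $r\leq4$,
$2n_5\equiv\alpha$, $2n_6\equiv-2h\alpha$, $2n_7\equiv-2h\alpha'$, and
$n_8\equiv h(2\alpha+\alpha')$. We also choose $*$ so that the integer vector in the
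table is primitive and differs from $\mu$ modulo~$2$. These are congruence conditions
on $*$.

\emph{Step 1: nine points in convex position.} Write the functionals as
\[
n(i,j,k)=\ka\bigl(\xi_1k+\xi_2(i+k)+\xi_3(i+j)\bigr),\qquad\xi=(\xi_2,\xi_3).
\]
If $\xi_1>0$ and $i>k$, then $n(\iota V)>n(V)$. Let $o=(-1/\ka,1/\ka)$ be the
$\xi$-coordinate of $(0,1,*)$, and put
\[
\varphi(\xi)=1-1.01\,\xi_2-3\,\xi_3+10^{-3}\|\xi-o\| .
\]
For a large $L$ consider the convex cone $\xi_1=L\varphi(\xi)$. Choose $L$ so that
its apex is $n_1=\dots=n_4$. For $r=1,\dots,4$, let $J_r$ be the segment of the cone
lying over $o+[0.99,2]\cdot(0.36,\,0.01r)$. For $r=5,\dots,8$, choose $*$ so that
$n_r$ is at a distance from the cone bounded independently of $L$, and let
$J_r=\{n_r\}$. Let $J_0=\{n_0\}$. The sets $J_1,\dots,J_8$ lie over eight different
rays from $o$, and $\varphi>0$ on them. All nine sets have positive coordinates and
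satisfy $\xi_2+\xi_3>0.35$.

For $r\geq1$, let $V_r$ be the real vector for which $\{n\mid n(V_r)=1\}$ contains
$J_r$ and is parallel to the tangent plane of the cone along the $r$-th ray. Then
$\ka(k,i+k,i+j)\approx(0^+,1.01,3)$ at $V_r$. Define $V_0$ by $\ka k=1/4$,
$\ka(i+j)=3$, and $n_0(V_0)=1$. Let $F_0=(2.9/\ka,0,0)$ and $F_1=(0,10,0)$. For large
$L$ we have:
\begin{equation}\label{eq:convex}
\begin{gathered}
\text{each $n\in J_r$ is $1$ at $V_r$, and greater than $1$ at the $V_{r'}$ with $r'\neq r$,}\\
\text{at all the $\iota V_{r'}$, and at $F_0$, $\iota F_0$, $F_1$.}
\end{gathered}
\end{equation}
For $r,r'\geq1$ this is the convexity of $\varphi$. For $r=0$ it holds because
$\varphi(1,0)<0$, for $r'=0$ because $L$ is large, and for $F_0$ because
$2.9\cdot0.35>1$. All the $V_r$ satisfy $i>k$, $j>k$, and $\ka(i+j)>2.98$.

\emph{Step 2: the prime $2$.} Choose isomorphisms $g_r$ over $\ZZ_2$ with
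$n_r\circ g_r=v_1$, $\mu\circ g_r=v_2$, and the determinant required
by~\eqref{eq:g}. Choose generic $2$-adic points $A,\dots,E'$ in the plane $v_2=1$,
with $A,P,B$ in $v_3=0$. For the other vertices of the tail introduced below, except
$y^m$, choose generic $2$-adic points in the plane $\mu=1$, with $b$ and $b'$ odd.
The vertices of any face to be considered then span the plane $\mu=1$. So all integer
data which are close enough $2$-adically to these give faces of odd level. From now
on the $g_r$ are required to satisfy~\eqref{eq:g} and these congruences, say modulo
$q$. Such $g_r$ exist by strong approximation in $SL_2\ltimes\mathbb G_a^2$.

\emph{Step 3: the maps $g_r$.} Let $P=(1,\theta,0)$ with $\theta$ irrational. The
elements of $SL_3(\ZZ)$ which fix $n_r$ and are trivial modulo $q$ act on the plane
$n_r=1$ as a subgroup of finite index of $SL_2(\ZZ)\ltimes\ZZ^2$. The orbits of
irrational points are dense. So we can take $g_rP$ arbitrarily close to $V_r$. Move
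$\theta$ to a nearby rational number and replace $V_r$ by $g_rP$.

For $r=1,\dots,4$, choose an integer functional $\varpi$ vanishing at $V_r$, close
to the direction of $J_r$, and not proportional to $v_3\circ g_r^{-1}$. Let $w\neq0$
be an integer vector killed by $n_r$ and $\varpi$. Compose $g_r$ with the
transvection $v\mapsto v+lq\,\varpi(v)w$, $l\in\ZZ$. This preserves $n_r$, $V_r$, and
the congruences, and it adds to $v_3\circ g_r^{-1}$ a multiple of $\varpi$
proportional to $l$. Hence, for a small $\varepsilon>0$, we can choose $l$ of size
about $1/\varepsilon$ so that the segment
\begin{equation}\label{eq:segment}
(v_1+x\,v_3)\circ g_r^{-1}
\end{equation}
is as close to $J_r$ as we wish. Here $x\in[-2\varepsilon,-0.99\varepsilon]$ for
$r=1,2$, and $x\in[0.99\varepsilon,2\varepsilon]$ for $r=3,4$. For the other rows,
the segment~\eqref{eq:segment} with $|x|\leq2\varepsilon$ is close to $J_r$. Replace
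each $J_r$ by the corresponding segment. Property~\eqref{eq:convex} still holds.

\emph{Step 4: the vertices.} For a small $\eta>0$ put
\begin{gather*}
A,B=P+\eta^2(\eta P\pm e_2),\qquad C,D=P+\eta(\varepsilon P\pm e_3),\\
E',E=P+\eta(-0.99\,\varepsilon P\pm e_3).
\end{gather*}
The functional $v_1+xv_3$ is smaller at $P$ than at $A$ and $B$. It is smaller at $P$
than at $C$, $C'$, $E'$ when $x$ is greater than $-\varepsilon$, $-2\varepsilon$,
$0.99\varepsilon$, respectively, and symmetrically for $D$, $D'$, $E$. So in each
row the two apexes cut out a subsegment of $J_r$.

We surround each $V_r$ by three points $V_r+\eta_0w_l$, with
$\eta\ll\eta_0\ll1$, such that the inequalities $n(w_l)\geq0$ define a thin triangle
around $J_r$ in the plane $n(V_r)=1$. We call them the \emph{frame} of row $r$. The
frames, $F_0$, $F_1$, and their mirror images span a symmetric \emph{coarse} diagram,
in which every frame is a face. Add the images under $g_r$ of $A$, $B$, and the two
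apexes of row $r$, together with their mirror images. By~\eqref{eq:convex} this only
subdivides the frames, and $g_r(AB)$ is an edge between the two triangles given by
the apexes. Adding $g_rP$ replaces these two triangles by four, and changes nothing
else. We add $g_rP$ if the sign of row $r$ is $+$, and $\iota g_rP$ if it is~$-$.

Perturb the frames and the vectors $A,\dots,E'$ generically, keeping $A,P,B$ in
$v_3=0$. Then all faces are triangles or symmetric trapezoids. Multiply everything by
a large factor, and move these free vectors by a bounded amount to lattice points in
prescribed residue classes, primitive at all odd primes. The point $F_0$ becomes a
primitive vector $(d,b,0)$, with $b\geq100$ fixed. The point $F_1$ becomes the pair
$(1,b',0)$, $\iota(1,b',0)$. Since $0.99\cdot2.98>2.9$, all the other vertices have
higher weight than $X^dy^b$. Finally, add $y^m$ with $m$ large, odd, and prime to
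$ab$. Generic coefficients now give polynomials $\bar f,\bar f',f,f'$ as in
section~\ref{sec:mirror}.

\subsection{The congruences at $\ka$}

\begin{lem}\label{lem:adm}
If $\ka$ is large enough, the residue classes can be chosen so that $(f,f')$ is
admissible.
\end{lem}

\begin{proof}
Condition~\ref{A4} holds by construction, the vertices are primitive, and the levels
are odd. The levels $ab$ and $m$ of the body and the ear are coprime.

We impose $\mu\equiv1$ and $\alpha+\alpha'\equiv0$ modulo $\ka$ at all the vertices
of the tail except $y^m$. By~\eqref{eq:g}, for $A,\dots,E'$ this means $v_2\equiv1$
and $v_3\equiv0$ in every row. On such points we use the coordinates
\[
u=k,\qquad s=(\mu-1)/\ka,\qquad w=(\alpha+\alpha')/\ka .
\]
Modulo $\ka$ we have $\alpha=u-\frac12$, the mirror is $u\mapsto1-u$, and the planes
$k=0$ and $i=0$ are $u=0$ and $u=1$. In particular $a\equiv b\equiv-\frac12$. The
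residues of the frame vertices are free. So are the residues of $s,w$ at $(d,b,0)$
and of $w$ at $(1,b',0)$. Within any one row, the residues of the two apexes are
free, and those of $A,P,B$ are free in a plane on which $w$ is an affine function
of~$u$.

There are fewer than $200$ vertices. It is therefore enough to express the remaining
conditions as the non-vanishing of boundedly many polynomials of bounded degree in
these residues and in $m$, none of which is identically zero modulo $\ka$.

Condition~\ref{A1} is of this type. We also require that each face of the tail, other
than the ear, has non-zero area in the $(u,s)$-plane modulo $\ka$. Its equation is
then $w=a_1u+a_2s+a_3$. Up to a unit, its primitive normal is congruent to
$\alpha+\alpha'-a_2\mu$ and its level to $-a_2$. The body and the ear have
$a_2\equiv\frac13$ and $a_2\equiv-2m$. So~\ref{A2} and the first part of~\ref{A3} say
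that $a_2$ is non-zero and different on adjacent faces. Each of these conditions is
achieved by moving one free vertex in the direction of $w$, or by changing~$m$.

A polygon of sufficiently large lattice width satisfies~\ref{A5}, see~\cite{AHN}.
This is the case for the body. For a face of the tail of $f$, let $n\in\Lambda^*$ be
non-constant on it. If $n\in\ZZ^3$, it varies by at least $\ka$. Otherwise, its
variations along the edges are non-zero integers, proportional modulo $\ka$ to the
variations of $\alpha$ along the edges of $\bar f$. So it suffices to exclude
boundedly many values for the ratio of two of the latter. The same applies to~$f'$.

It remains to exclude $\ka$-torsion in $H_1(\bar K)$. The chains of the plumbing graph
have determinants prime to $\ka$. So, as in~\cite[\S4]{ACM}, we need the determinant
of the intersection matrix of the partial resolution given by the faces. Multiply its
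rows and columns by the orders of $y$, which are units modulo $\ka$. Since the
divisor of $y$ is principal, we obtain up to sign a weighted Laplacian of the dual
graph, with the unit $a(b-1)$ added in the diagonal entry of the body. The weight of
an inner edge is $1/\gamma_e$, where $\gamma_e$ is the jump across $e$ of the gradient
of the height $j(i,k)$, divided by the length of $e$ in the $(i,k)$-plane. Up to a
common factor, $\gamma_e$ can be computed from the height $w(u,s)$, and it is then a
unit by the previous conditions. By the matrix-tree theorem and planar duality, we
must show that the quadratic form
\[
\sum_{e=VW}\gamma_e\,(x_V-x_W)^2,\qquad x_V=0\text{ on the coordinate planes},
\]
is non-degenerate modulo $\ka$.

Its determinant is the product of the determinant for the coarse diagram and of those
for the subdivided frames, with $x=0$ on the frame. Indeed, $\gamma_e$ is linear in
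the height. The form attached to a height supported on one triangle has the affine
functions in its radical. So it contributes nothing to the three corners once the
interior variables are eliminated.

Each factor is a rational function of the vertices which depends only on the
combinatorics, and it is positive at a real convex configuration. The coarse diagram
has such a realization with mirror $u\mapsto1-u$ and boundary in $u=0,1$, namely its
image under the projective map
\[
(u,s,w)=(k,\,1,\,2j+i-k)/(i+k).
\]
A subdivided frame has one by construction, and its residues are unconstrained up to
adding an affine function to $w$. So none of these finitely many rational functions
is identically zero over $\QQ$, and hence none is so modulo a large prime.
\end{proof}

\subsection{The multiplicities}

\begin{thm}\label{thm:main}
There are infinitely many pairs of Newton non-degenerate polynomials
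$f,f'\in\CC[x,y,z]$, with isolated singularities at the origin, such that the germs
$(\CC^3,\{f=0\},0)$ and $(\CC^3,\{f'=0\},0)$ are homeomorphic and the multiplicities
of $f$ and $f'$ at the origin are different.
\end{thm}

\begin{proof}
Take the admissible pair of Lemma~\ref{lem:adm}. By~\eqref{eq:g}, adding $g_rP$ to the
symmetric diagram changes $\sigma_\lambda$ by the terms of $s_r$ with index $j$, and
adding $\iota g_rP$ changes it by those with index $j'$. So
$\sigma_\lambda(f)-\sigma_\lambda(f')=\sum_r\pm s_r$, which is zero by
Lemma~\ref{lem:rel}. By Theorem~\ref{thm:crit} the two germs are homeomorphic.

The multiplicity of $f$ is the minimum of $n_0=(\ka,1,\ka)$ on the exponents of
$\bar f$, and similarly for $f'$. The functional $n_0$ is the point $x=0$ of $J_0$,
and it lies strictly between the bounds $\pm2\varepsilon$ given by the apexes of
row~$0$. By~\eqref{eq:convex}, its minimum on the exponents of $\bar f$ and $\bar f'$
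taken together is attained only at $g_0P$. This is an exponent of $\bar f$ and not of
$\bar f'$. Hence $f$ has strictly smaller multiplicity than $f'$. Larger scale
factors give arbitrarily large multiplicities.
\end{proof}

\begin{rem}
The initial form of $f$ is a monomial in all three variables. So the complement of
its projective tangent cone has Euler characteristic zero, as A'Campo's
formula~\cite{AC} requires of the germ of lower multiplicity in any counterexample.
The links have positive genus and their graphs have cycles, in agreement
with~\cite{BN}. We do not know whether there is a counterexample with a rational
homology sphere link.
\end{rem}

\end{document}
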